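\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\def\R{\mathbb R}\def\ree{\R^{n+1}}\def\W{\mathcal W}\def\E{\mathbb E}
\def\pom{\partial\Omega}\def\w{\omega}\def\eps{\varepsilon}\def\fa{\mathfrak a}
\def\div{\operatorname{div}}\def\dist{\operatorname{dist}}
\def\osc{\operatornamewithlimits{osc}}\def\tr{\operatorname{tr}}
\def\avg{\operatornamewithlimits{avg}}

\begin{document}

\title[Perturbations of the solution space]{Absolute continuity of elliptic measure\\
under perturbations of the solution space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ and $L_0$ be real, possibly non-symmetric and degenerate, divergence form
elliptic operators in an open set $\Omega\subset\ree$. For a Whitney ball $B$, let
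$\eps_B$ be the error with which solutions of $L$ can be approximated in $L^1(B)$ by
solutions of $L_0$. We show that a bound on the Green potential of
$\eps^2/\dist(\cdot,\pom)^2$ forces a reverse H\"older inequality between the two
elliptic measures. The coefficients need not be close, and for uniformly elliptic
operators no regularity or connectivity of $\Omega$ is required. There are three
consequences. (i) The $A_\infty$ property on boundaries of mixed dimension, and the
weak-$A_\infty$ property in domains without Harnack chains, are stable under these
perturbations. (ii) The characterization of chord-arc domains by elliptic measure holds
for all operators that homogenize on Whitney balls with square Carleson errors, a class
containing both the Dahlberg--Kenig--Pipher operators and the $t$-independent ones.
(iii) We determine exactly the functions $b$ on the half-space for which
$|A-I|\le b$ implies $A_\infty$: the squared $L^1$ averages of $b$ over Whitney boxes
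must satisfy a Carleson condition.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $L=-\div(A\nabla)$ be a real elliptic operator in $\Omega\subset\ree$, with elliptic
measure $\w_L$. David, Feneuil and Mayboroda \cite{DFM} developed a theory of degenerate
operators that allows $\pom$, equipped with a doubling measure $\mu$, to have pieces of
several dimensions. In that framework Cao and Yabuta \cite{CY} proved that
$\w_L\in A_\infty(\mu)$ is equivalent to solvability of the Dirichlet problem in some
$L^p$, to solvability in BMO, to Carleson measure estimates, and to the control of square
functions by non-tangential maximal functions. The question behind these equivalences is
which operators have such properties. Ellipticity is not enough \cite{CFK}, and the known
answers fall into three groups.

The first is perturbative. After work of Dahlberg \cite{Da}, Fefferman, Kenig and Pipher
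\cite{FKP} showed that $A_\infty$ passes from $L_0$ to $L$ if the suprema of $|A-A_0|$ over
Whitney boxes satisfy a square Carleson condition. This was extended to $1$-sided
chord-arc domains \cite{CHMT}, to uniform domains with the capacity density condition
\cite{AHMT}, and to degenerate operators \cite{MP,FP}. Feneuil and Poggi \cite{FP} also
allow certain scalar and antisymmetric perturbations. All these results use the doubling
of elliptic measure and the change of pole formula. Without Harnack chains, Cao,
Hidalgo-Palencia and Martell \cite{CHM} obtained the stability of a corona decomposition,
a property weaker than $L^p$ solvability.

The second group concerns slowly varying coefficients, which satisfy the
Dahlberg--Kenig--Pipher (DKP) condition \cite{KP}; see \cite{DLM,BTZ} for a version with
$L^2$ averages. For DKP operators in $1$-sided chord-arc domains, Hofmann, Martell,
Mayboroda, Toro and Zhao \cite{HMMTZ} proved that $A_\infty$ is equivalent to uniform
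rectifiability.

The third group concerns coefficients that oscillate at every point but have a special
structure. Examples are the $t$-independent coefficients \cite{JK,HKMP}, and the periodic
ones of Kenig and Shen \cite{KS} and of David, Gloria, Qi and Mayboroda \cite{DGQM}.

We prove a perturbation theorem that compares the \emph{solutions} of two operators
instead of their coefficients, and that uses nothing about the boundary. It contains the
theorem of \cite{FKP}, and it reduces the $t$-independent case to the DKP case.

\subsection{Main results}
Write $\delta(X)=\dist(X,\pom)$ and $\Delta(x,r)=B(x,r)\cap\pom$. Let $dm=w\,dX$ be a
measure on an open set $\Omega\subsetneq\ree$. We work in either of two settings.
\begin{itemize}
\item[(S1)] $w\equiv1$ and $\Omega$ is arbitrary (bounded, if $n=1$).
\item[(S2)] $(\Omega,m,\mu)$ satisfies the hypotheses (H1)--(H6) of \cite{DFM,CY}.
\end{itemize}
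Those hypotheses are the following. The set $\Omega$ has corkscrew points and Harnack
chains. The measure $\mu$ is doubling with support $\pom$, $w>0$ a.e., and $m$ is doubling
on $\overline\Omega$. The ratio $\rho(x,r)=m(B(x,r)\cap\Omega)/(r\mu(\Delta(x,r)))$ obeys
$\rho(x,r)\le C(r/s)^{1-c}\rho(x,s)$ for $s<r$. Finally, the gradient is closable and a
$(1,2)$-Poincar\'e inequality for $m$ holds on balls $B$ with $2B\subset\Omega$.

All operators have real, not necessarily symmetric, coefficients with
\[
\Lambda^{-1}w|\xi|^2\le A\xi\cdot\xi,\qquad |A\xi\cdot\xi'|\le\Lambda w|\xi||\xi'|.
\]
For balls $B\subset B^*\subset\Omega$, let $d(L,L_0;B^*,B)$ be the least $\eps\ge0$ such
that for every solution of $Lu=0$ in $B^*$ there is a solution of $L_0h=0$ in $B$ with
\begin{equation}\label{eq:d}
\fint_B|u-h|\,dm\le\eps\osc_{B^*}u .
\end{equation}
Always $d\le1$. We fix a Whitney family $\W$ of balls $B=B(X_B,r_B)$ with
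$r_B=\delta(X_B)/100$ (Section \ref{sec:not}), and set
\begin{equation}\label{eq:UP}
\eps_B:=d(L,L_0;8B,B),\qquad U:=\sum_{B\in\W}\frac{\eps_B^2}{r_B^2}\mathbf 1_B,\qquad
P(X):=\iint_\Omega G_{L_0}(X,Y)U(Y)\,dm(Y).
\end{equation}
One has $\eps_B\lesssim\|w^{-1}(A-A_0)\|_{L^\infty(B)}$, but $\eps_B$ can be arbitrarily
small while $|A-A_0|\simeq w$ everywhere.

\begin{theorem}\label{thm:main}
Assume {\rm(S1)} or {\rm(S2)}. There is a constant $C$, depending only on $n$, $\Lambda$
and, in {\rm(S2)}, the constants in {\rm(H1)--(H6)}, such that the following hold.
\begin{enumerate}
\item[(i)] If $P(X)<\infty$, then $\w_{L_0}^X\ll\w_L^X$ and
\[
\int\log^+\frac{d\w_{L_0}^X}{d\w_L^X}\,d\w_{L_0}^X\le C(1+P(X)).
\]
\item[(ii)] If $P\le M$ in $\Omega$, where $M>0$, and $p=1+C(\sqrt M+M)$, then
\[
\int f\,d\w_{L_0}^X\le C\Big(\int f^p\,d\w_L^X\Big)^{1/p}
\qquad\text{for all $X\in\Omega$ and all Borel $f\ge0$.}
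\]
\end{enumerate}
\end{theorem}

When a boundary measure $\mu$ is present, we assume that $\Omega$ is bounded or that
$\pom$ is unbounded. Let $\widehat X\in\pom$ be a point nearest to $X$, and put
$\Delta_X=\Delta(\widehat X,10\delta(X))$ and $\Delta_B=\Delta_{X_B}$. A sequence
$(\eps_B)_{B\in\W}$ is \emph{square Carleson} if
\[
\sum_{X_B\in B(x,r)}\eps_B^2\,\mu(\Delta_B)\le C\mu(\Delta(x,r)),\qquad x\in\pom,\ r>0 .
\]
For an $n$-dimensional Ahlfors--David regular (ADR) boundary we take
$\mu=\sigma:=\mathcal H^n|_{\pom}$.

\begin{theorem}\label{thm:Ainfty}
Suppose that $\eps_B=d(L,L_0;8B,B)$ is square Carleson.
\begin{enumerate}
\item[(a)] Assume {\rm(S2)}. If $\w_{L_0}\in A_\infty(\mu)$, then $\w_L\in A_\infty(\mu)$.
Hence $L$ has all the properties listed in \cite[Theorem 1.3]{CY}.
\item[(b)] Let $w\equiv1$ and $n\ge2$, and let $\Omega$ have corkscrew points and an ADR
boundary. If $\w_{L_0}\in$ weak-$A_\infty(\sigma)$, then $\w_L\in$ weak-$A_\infty(\sigma)$.
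\end{enumerate}
\end{theorem}

To our knowledge, Theorem \ref{thm:main} in (S1) and Theorem \ref{thm:Ainfty}(b) are new
even when $\eps_B$ is replaced by $\|A-A_0\|_{L^\infty(B)}$.

\subsection{Applications}
\noindent$\bullet$ \textbf{Application 1: operators that homogenize.}
Let $w\equiv1$. We say that $L$ satisfies the \emph{homogenized DKP condition} if there are
constant coefficient operators $\bar L_B$, $B\in\W$, with uniformly bounded ellipticity
constants, such that
\[
\mathcal E_B:=\sup\big\{d(L,\bar L_B;2B',B')+d(\bar L_B,L;2B',B'):\
B'\subset10B,\ r_{B'}\ge r_B/10\big\}
\]
is square Carleson. The supremum is over all balls $B'$ as indicated.

\begin{theorem}\label{thm:DKP}
Let $n\ge2$, and let $\Omega$ have corkscrew points, Harnack chains and an ADR boundary. If
$L$ satisfies the homogenized DKP condition, then $\w_L\in A_\infty(\sigma)$ if and only if
$\pom$ is uniformly rectifiable. The condition holds in each of the following cases.
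\begin{enumerate}
\item[(1)] The $L^1$ oscillations $\fint_{20B}|A-\fint_{20B}A|$ are square Carleson.
\item[(2)] On the balls $40B$ there are correctors with square Carleson errors, in the
sense of Lemma \ref{lem:corr}.
\item[(3)] $\Omega=\ree_+$ and $A(x,t)=A(x)$.
\end{enumerate}
\end{theorem}

Case (1) includes the DKP condition and its $L^2$ averaged version. In case (3) the
conclusion is the theorem of Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP}. The new
point there is that one hypothesis covers both classes, and that the solution of the Kato
problem is not used. We do use the theorem of \cite{HMMTZ}.

\medskip\noindent$\bullet$ \textbf{Application 2: the exact size of admissible perturbations.}
For a dyadic cube $Q\subset\R^n$, let $I_Q=Q\times(\ell(Q),2\ell(Q)]$.

\begin{theorem}\label{thm:iff}
Let $n\ge1$, let $b:\ree_+\to[0,1/2]$ be measurable, and put $\beta_Q=\fint_{I_Q}b$. The
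following are equivalent.
\begin{enumerate}
\item[(a)] $\sum_{Q\subset Q_0}\beta_Q^2|Q|\le C|Q_0|$ for every dyadic cube $Q_0$.
\item[(b)] $\w_L\in A_\infty(dx)$ for every real matrix $A$ with $|A-I|\le b$.
\item[(c)] $\w_L\in A_\infty(dx)$ for every $A=aI$ with $a$ scalar and $|a-1|\le b$.
\end{enumerate}
\end{theorem}

The condition of \cite{FKP} is therefore sharp only for majorants that are essentially
constant on Whitney boxes. For instance, let $b=\frac12\mathbf 1_E$, where $E$ occupies a
fraction $\phi_k$ of each box of side $2^{-k}$. The condition of \cite{FKP} requires that
only finitely many $\phi_k$ be nonzero. Its version with $L^2$ averages requires
$\sum\phi_k<\infty$. The true condition is $\sum\phi_k^2<\infty$.

\medskip
The proof of Theorem \ref{thm:main} goes as follows. Given a positive solution $u$ of $L$,
we glue its local approximants into a function $\tilde u\simeq u$. This function solves
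$L_0$ up to an error of order $\eps|\nabla\tilde u|$. A concave function of $\tilde u$
gains a term $|\nabla\tilde u|^2$, which absorbs the error at a cost $\eps^2$. This is an
analytic counterpart of Kakutani's criterion for product measures \cite{Ka} and of the
reverse H\"older inequality for exponentials of BMO martingales \cite{Kz}. Those results do
not apply directly, since diffusions with different matrices have mutually singular laws.
For Theorem \ref{thm:DKP}(2)--(3) we borrow two-scale expansions and the monotonicity of
coarse-grained matrices from quantitative homogenization \cite{AKM}. The necessity in
Theorem \ref{thm:iff} comes from random signs and the usual duality between entropy and
exponential moments.

Section \ref{sec:pre} fixes notation and recalls the elliptic theory, and Section
\ref{sec:aux} contains the main lemmas. Theorems \ref{thm:main} and \ref{thm:Ainfty} are
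proved in Section \ref{sec:main}, Theorem \ref{thm:DKP} in Section \ref{sec:DKP}, and
Theorem \ref{thm:iff} in Section \ref{sec:iff}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}\label{sec:not}
We write $\varphi_B=\fint_B\varphi\,dm$. In Sections \ref{sec:aux} and \ref{sec:proofmain},
implicit constants depend only on the parameters named in Theorem \ref{thm:main}. Later
they may also depend on the constants in the hypotheses at hand.

Choose $\W$ maximal among the families of balls $B(X,\delta(X)/100)$ for which the balls
$\frac1{40}B$ are disjoint. Then the balls $\frac18B$ cover $\Omega$. Write $B\sim B'$ if
$20B\cap20B'\ne\emptyset$. Each ball has boundedly many such neighbours, and they have
comparable radii and measures. In particular, summing over neighbours preserves the square
Carleson property. Fix a partition of unity $\eta_B\in C_c^\infty(\frac14B)$ with
$0\le\eta_B\le1$ and $|\nabla\eta_B|\lesssim r_B^{-1}$. Finally, put
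\[
\fa(u,\varphi):=\iint_\Omega A_0\nabla u\cdot\nabla\varphi\,dX,\qquad
[\xi]:=A_0\xi\cdot\xi .
\]

\subsection{Elliptic measure and Green function}
The following facts are in \cite{GT,K} for (S1) and in \cite{DFM} for (S2); see also
\cite[Section 2.4]{CY}.

On balls with $2B\subset\Omega$, solutions satisfy the Caccioppoli inequality, the Moser
bound $\sup_B|u|\lesssim\fint_{2B}|u|\,dm$, and interior H\"older estimates. It follows, by
compactness and Fatou's lemma, that the least constant in \eqref{eq:d} exists. Nonnegative
supersolutions satisfy the weak Harnack inequality. Moser's iteration also allows bounded
terms of order zero: if $u\ge0$ solves $Lu=w(qu+f)$ in $2B$ with $|q|\lesssim r_B^{-2}$, then
\begin{equation}\label{eq:Harnack}
\sup_Bu\lesssim\inf_Bu+r_B^2\|f\|_\infty .
\end{equation}

The completion $W_0$ of $C_c^\infty(\Omega)$ for the norm $\|\nabla\varphi\|_{L^2(m)}$ embeds
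in $L^2_{\rm loc}(\Omega,m)$. Let $\mathcal F=\R+C_c^\infty(\ree)$. For $f\in\mathcal F$
there is a unique solution $u$ of $Lu=0$ with $u-f\in W_0$. It satisfies
$\inf f\le u\le\sup f$ and
\[
u(X)=\int f\,d\w_L^X,
\]
where $\w_L^X$ is a probability measure on $\pom\cup\{\infty\}$.

The potential $P$ in \eqref{eq:UP} is the increasing limit of the functions $P_k\in W_0$
defined by $\fa(P_k,\varphi)=\iint U_k\varphi\,dm$, where $U_k$ are finite partial sums of
$U$. Since $U\lesssim\delta^{-2}$, \eqref{eq:Harnack} gives
\begin{equation}\label{eq:Ploc}
\sup_BP\lesssim1+P(X),\qquad X\in B\in\W .
\end{equation}
If $P$ is bounded, it is a weak solution of $L_0P=wU$.

In both cases of Theorem \ref{thm:Ainfty} we also have the following.
\begin{enumerate}
\item[(B1)] $\w_L^X(\Delta_X)\ge c$.
\item[(B2)] A bounded solution in $B(x,R)\cap\Omega$ that vanishes on $\Delta(x,R)$
satisfies $|u(X)|\le C(|X-x|/R)^\alpha\sup|u|$, for some $\alpha>0$.
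\item[(B3)] $r_B^{-2}\iint_BG_L(X,Y)\,dm(Y)\le C$ for $X\in B\in\W$.
\end{enumerate}
Here (B3) follows by integrating the pointwise upper bounds for the Green function.

We say that $\w_L\in$ weak-$A_\infty(\mu)$ if there are $C,\gamma>0$ such that
\[
\w_L^X(F)\le C\big(\mu(F)/\mu(\Delta(x,r))\big)^\gamma\,\w_L^X(\Delta(x,2r))
\]
whenever $F\subset\Delta(x,r)$ and $X\notin B(x,4r)$. In (S2) elliptic measure is doubling,
and this is the class $A_\infty(\mu)$. We use two criteria.

\begin{lemma}\label{lem:crit}
{\rm(a)} \cite[Section 2.4]{CY} In {\rm(S2)}, let $X_\Delta$ be a corkscrew point for the
surface ball $\Delta$. Then $\w_L\in A_\infty(\mu)$ if and only if there are $C,\gamma>0$
such that $\mu(F)/\mu(\Delta)\le C\w_L^{X_\Delta}(F)^\gamma$ for all $\Delta$ and all Borel
$F\subset\Delta$.

{\rm(b)} \cite{BL,HL} In the setting of Theorem \ref{thm:Ainfty}{\rm(b)}, suppose there are
$\eta,c>0$ such that $\w_L^X(F)\ge c$ whenever $X\in\Omega$, $F\subset\Delta_X$ and
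$\sigma(F)\ge(1-\eta)\sigma(\Delta_X)$. Then $\w_L\in$ weak-$A_\infty(\sigma)$.
\end{lemma}

\section{Auxiliary results}\label{sec:aux}
We may assume here that $\Omega$ is connected, since Theorem \ref{thm:main} can be proved
one component at a time.

\subsection{Regular functions}
Call a positive function $\varphi$ \emph{regular} if, for all $B\in\W$,
\[
\varphi\simeq\varphi_B\ \text{ on }20B,\qquad
r_B^2\fint_B|\nabla\varphi|^2\,dm\lesssim\varphi_B^2 .
\]
Positive solutions are regular. So are products of boundedly many regular functions raised
to powers in $[-1,1]$. Call $\varphi$ \emph{summable} if
$\iint\delta^{-2}\varphi\,dm<\infty$.

Call a function $v$ \emph{tame} if it is bounded and
$\sup_{B\in\W}r_B^2\fint_B|\nabla v|^2dm<\infty$. Bounded solutions and bounded regular
functions are tame. If $v$ is tame and $\varphi$ is regular and summable, then the
Cauchy--Schwarz inequality on each ball gives
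\begin{equation}\label{eq:sum}
\fa(v,\varphi)=\sum_B\fa(v,\eta_B\varphi)=\sum_B\fa(\eta_Bv,\varphi),
\end{equation}
with absolute convergence of the integral and of both series.

\subsection{Gluing the local approximants}

\begin{lemma}\label{lem:glue}
Let $Lu=0$ in $\Omega$, with $0<\inf u\le\sup u<\infty$. There is a regular function
$\tilde u\simeq u$ such that, for every regular summable $\varphi$ and every $0<s\le1$,
\begin{equation}\label{eq:glue}
|\fa(\tilde u,\varphi/\tilde u)|\le s\iint\varphi\,[\nabla\log\tilde u]\,dX
+\frac{C_1}{s}\iint U\varphi\,dm .
\end{equation}
The constant $C_1$ does not depend on $u$, and depends on $\varphi$ only through its
regularity constants.
\end{lemma}

\begin{proof}
Put $o_B=u_B^{-1}\osc_{8B}u$. By Harnack's inequality, $o_B\lesssim1$. We claim that there
are solutions $h_B$ of $L_0$ in $B$ with
\begin{equation}\label{eq:hB}
h_B\simeq u_B\ \text{ on }\tfrac12B,\qquad\fint_B|u-h_B|\,dm\lesssim\eps_Bo_Bu_B .
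\end{equation}
Let $h$ be given by \eqref{eq:d}. Then $\fint_B|h|\,dm\lesssim u_B$, so $h/u_B$ and $u/u_B$
are uniformly H\"older continuous on $\frac34B$ at scale $r_B$. Since $m$ is doubling, there
is $\eps_0>0$ such that $\eps_B\le\eps_0$ implies $|h-u|\le u/2$ on $\frac12B$. In that case
take $h_B=h$. If $\eps_B>\eps_0$, take for $h_B$ the constant $u_B$. This proves the claim.

Define $\tilde u=\sum_B\eta_Bh_B$. By \eqref{eq:hB} and Caccioppoli's inequality,
$\tilde u\simeq u$ and $\tilde u$ is regular. On $\frac14B$ we have
\[
\tilde u-h_B=\sum_{B'}\eta_{B'}(h_{B'}-h_B).
\]
If $Y\in\frac14B\cap\frac14B'$, then $B(Y,r_B/2)\subset B\cap B'$. On this ball $h_{B'}-h_B$
is a solution of $L_0$, and by \eqref{eq:hB} the mean of its absolute value is
$\lesssim(\eps_Bo_B+\eps_{B'}o_{B'})u_B$. The Moser and Caccioppoli estimates turn this
$L^1$ bound into an energy bound:
\[
r_B\Big(\fint_{\frac14B}|\nabla(\tilde u-h_B)|^2dm\Big)^{1/2}
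\lesssim u_B\sum_{B'\sim B}\eps_{B'}o_{B'} .
\]
Let $\kappa_B=r_B^{-2}m(B)\varphi_B$. These numbers are comparable for neighbouring balls.
The function $\varphi/\tilde u$ is regular and summable, and
$\fa(h_B,\eta_B\varphi/\tilde u)=0$. Hence \eqref{eq:sum} gives
\begin{equation}\label{eq:err}
|\fa(\tilde u,\varphi/\tilde u)|\le\sum_B|\fa(\tilde u-h_B,\eta_B\varphi/\tilde u)|
\lesssim\sum_B\kappa_B\eps_Bo_B .
\end{equation}

It remains to compare $o_B$ with
$\tilde o_B:=r_B(\fint_B|\nabla\log\tilde u|^2dm)^{1/2}$. Apply the Moser bound to the
solution $u-\tilde u_{16B}$ of $L$. Then use \eqref{eq:hB}, $o_{B'}\lesssim1$, and the
Poincar\'e inequality for $\tilde u$. We obtain
\[
o_B\lesssim\frac1{u_B}\fint_{16B}\big(|u-\tilde u|+|\tilde u-\tilde u_{16B}|\big)dm
\lesssim\sum_{B'\sim B}(\eps_{B'}+\tilde o_{B'}).
\]
The right side of \eqref{eq:err} is therefore at most a constant times
\[
\sum_B\kappa_B\eps_B^2+\Big(\sum_B\kappa_B\eps_B^2\Big)^{1/2}
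\Big(\sum_B\kappa_B\tilde o_B^2\Big)^{1/2}.
\]
Finally $\sum\kappa_B\eps_B^2=\iint U\varphi\,dm$ and
$\sum\kappa_B\tilde o_B^2\simeq\iint\varphi[\nabla\log\tilde u]\,dX$, so \eqref{eq:glue}
follows from Young's inequality.
\end{proof}

\subsection{Damped Green functions}
The Green function of $\Omega$ need not be summable, and that of a subdomain is not regular.
We damp it instead with a potential supported near the boundary.

\begin{lemma}\label{lem:g}
Fix $B_0\in\W$. There are summable functions $g_j$, regular uniformly in $j$ and $B_0$, and
probability measures $\nu_j\ll m$ on $\Omega$, with the following properties.
\begin{enumerate}
\item[(a)] $v_{B_0}=\fa(v,g_j)+\int v\,d\nu_j$ for every tame $v$.
\item[(b)] $\int|\varphi|\,d\nu_j\to0$ as $j\to\infty$, for every $\varphi\in W_0$.
\item[(c)] $\iint Ug_j\,dm\le P_{B_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_j\supset50B_0$ be compact sets whose interiors increase to $\Omega$. Put
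$V_j=\delta^{-2}\mathbf 1_{\Omega\setminus K_j}$. By the Lax--Milgram lemma there is $g_j$ in
$H_j:=W_0\cap L^2(V_j\,dm)$ such that
\begin{equation}\label{eq:g}
\fa(\varphi,g_j)+\iint V_j\varphi g_j\,dm=\varphi_{B_0},\qquad\varphi\in H_j .
\end{equation}
Testing with the negative part of $g_j$ gives $g_j\ge0$. Testing with $g_j$ shows that
$\|\nabla g_j\|_{L^2(m)}$ is bounded in $j$. Testing with $\min(g_j/s,1)$ and letting
$s\to0$ gives $\iint V_jg_j\,dm\le1$. Thus $g_j$ is summable. Set $d\nu_j=V_jg_j\,dm$.

Next test with $\eta^2/(g_j+s)$, where $\eta$ is a cutoff for $B_0$ in $2B_0$. After Young's
inequality we obtain
\[
\fint_{B_0}\frac{dm}{g_j+s}\lesssim\iint|\nabla\eta|^2dm\lesssim r_{B_0}^{-2}m(B_0).
\]
Hence $g_j\gtrsim r_{B_0}^2/m(B_0)$ on half of $B_0$. By the weak Harnack inequality the
same holds on all of $B_0$. Therefore
\[
L_0^\top g_j=wqg_j,\qquad q=\frac{\mathbf 1_{B_0}}{m(B_0)g_j}-V_j,\qquad
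|q|\lesssim\delta^{-2}.
\]
By \eqref{eq:Harnack} and Caccioppoli's inequality, $g_j$ is regular, with uniform constants.

To prove (a), take $\varphi=\eta_Bv$ in \eqref{eq:g} and use \eqref{eq:sum}. The choice
$v=1$ shows that $\nu_j$ is a probability measure.

For (b), apply \eqref{eq:g} to $|\varphi|$ with $\varphi\in C_c^\infty(\Omega)$. This gives
$\int|\varphi|\,d\nu_j\le C(B_0)\|\nabla\varphi\|_{L^2(m)}$, uniformly in $j$. By Fatou's
lemma the same holds on $W_0$. For $\varphi\in C_c^\infty(\Omega)$ the integral vanishes
when $j$ is large, so (b) follows by density.

Finally, \eqref{eq:g} gives $\fa(\varphi,g_j)\le\varphi_{B_0}$ for nonnegative
$\varphi\in W_0$ of compact support, and by density for all nonnegative $\varphi\in W_0$.
Taking $\varphi=P_k$ and letting $k\to\infty$ proves (c).
\end{proof}

\subsection{From coefficients to solutions}
We first record a triangle inequality:
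\begin{equation}\label{eq:tri}
d(L,L'';8B,B)\lesssim d(L,L';8B,4B)+d(L',L'';2B,B).
\end{equation}
It holds because, by the Moser bound, the first approximant has oscillation
$\lesssim\osc_{8B}u$ on $2B$.

\begin{lemma}\label{lem:coef}
Let $B$ be a ball with $4B\subset\Omega$.
\begin{enumerate}
\item[(a)] $d(L,L_0;2B,B)\lesssim\|w^{-1}(A-A_0)\|_{L^\infty(B)}$.
\item[(b)] If $w\equiv1$ and $\bar L$ has a constant elliptic matrix $\bar A$, then
\[
d(L,\bar L;2B,B)+d(\bar L,L;2B,B)\lesssim\beta:=\fint_{2B}|A-\bar A| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $h$ solve $L_0$ in $B$ with the boundary values of $u$. Then combine the energy
estimate for $u-h$ with the Poincar\'e and Caccioppoli inequalities.

For (b), normalize $r_B=1$ and the oscillation on $2B$ to be $1$. Put $D=A-\bar A$. Since
$D$ is bounded, $\|D\|_{L^2(2B)}\lesssim\beta^{1/2}$. Suppose that $Lu=0$ and $\bar Lh=0$ in
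a ball $B'\subset2B$, with $u-h\in H^1_0(B')$. Then $\bar L(u-h)=\div(D\nabla u)$. The Green
function of $\bar L$ in $B'$ satisfies $|\nabla_YG(X,Y)|\lesssim|X-Y|^{-n}$. Therefore
\begin{equation}\label{eq:L1}
\|u-h\|_{L^1(B')}\lesssim\int_{B'}|D||\nabla u| .
\end{equation}

Let $h$ be a solution of $\bar L$ in $2B$, and define $u$ in this way on $B'=B$. Since
$|\nabla h|\lesssim1$ on $B$, the energy estimate gives
$\|\nabla(u-h)\|_{L^2(B)}\lesssim\beta^{1/2}$. So the right side of \eqref{eq:L1} is
$\lesssim\beta+\beta^{1/2}\beta^{1/2}$, as required.

Conversely, let $u$ be a solution of $L$ in $2B$, and define $h$ on $B'=\frac32B$. Then
$z=u-h$ has $\|z\|_{L^1(B')}\lesssim\beta^{1/2}$ by \eqref{eq:L1} and Caccioppoli's
inequality. Also $|\nabla h|\lesssim1$ on $\frac54B$, and $Lz=\div(D\nabla h)$. Let
$z_1\in H_0^1(\frac54B)$ solve this last equation, so that
$\|z_1\|_{H^1}\lesssim\beta^{1/2}$. Then $z-z_1$ is a solution of $L$ in $\frac54B$ with
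$L^1$ norm $\lesssim\beta^{1/2}$. The Moser and Caccioppoli estimates now give
$\|\nabla z\|_{L^2(B)}\lesssim\beta^{1/2}$. Hence $\int_B|D||\nabla u|\lesssim\beta$. A
second application of \eqref{eq:L1}, now with $B'=B$, finishes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:Ainfty}}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}
Fix $X\in B_0\in\W$, and take $g_j,\nu_j$ from Lemma \ref{lem:g}. Let
$\bar\w=\fint_{B_0}\w_{L_0}^Y\,dm(Y)$. By Harnack's inequality, $\bar\w\simeq\w_{L_0}^X$.
Let $f\in\mathcal F$ have $\inf f>0$, and let $u$ be the solution of $L$ with datum $f$. We
claim that for every smooth function $\Phi$ on $(0,\infty)$,
\begin{equation}\label{eq:lim}
\lim_{j\to\infty}\int\Phi(u)\,d\nu_j=\int\Phi(f)\,d\bar\w .
\end{equation}
Let $h$ be the solution of $L_0$ with datum $\Phi(f)\in\mathcal F$. By \eqref{eq:sum},
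$\fa(h,g_j)=0$. So Lemma \ref{lem:g}(a) gives
$\int h\,d\nu_j=h_{B_0}=\int\Phi(f)\,d\bar\w$. Moreover
\[
|\Phi(u)-h|\le C_{\Phi,f}|u-f|+|\Phi(f)-h|,
\]
and both terms lie in $W_0$. Thus \eqref{eq:lim} follows from Lemma \ref{lem:g}(b).

Let $\tilde u$ be given by Lemma \ref{lem:glue}.

\medskip\noindent\emph{Proof of} (i). By \eqref{eq:glue} with $s=1$, Lemma \ref{lem:g}(c)
and \eqref{eq:Ploc},
\[
\fa(\log\tilde u,g_j)=\fa(\tilde u,g_j/\tilde u)+\iint g_j[\nabla\log\tilde u]\,dX
\ge-C(1+P(X)).
\]
Apply Lemma \ref{lem:g}(a) to $v=\log\tilde u$, which differs from $\log u$ by at most $C$.
With \eqref{eq:lim} and Harnack's inequality we obtain
\[
\int\log f\,d\bar\w\le\log\int f\,d\w_L^X+C(1+P(X)).
\]
By approximation in $L^1(\bar\w+\w_L^X)$, this holds for all bounded Borel $f\ge1$. Taking
$f=1+N\mathbf 1_F$ and letting $N\to\infty$ shows that $\bar\w\ll\w_L^X$. Let
$k=d\bar\w/d\w_L^X$. Taking $f=1+\min(k,N)$ gives
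$\int\log(1+k)\,d\bar\w\le C(1+P(X))$. Since $\w_{L_0}^X\lesssim\bar\w$, this proves (i).

\medskip\noindent\emph{Proof of} (ii). Let $Z=M+P$, so that $M\le Z\le2M$. Testing the
equation $L_0Z=wU\ge0$ with $\eta^2/Z$ gives
$\iint\eta^2|\nabla\log Z|^2dm\lesssim\iint|\nabla\eta|^2dm$. Hence $Z$ is regular, uniformly
in $M$. Put
\[
\theta=\frac1p,\qquad s=\frac{1-\theta}2,\qquad v=\tilde u^\theta Z^s,\qquad\varphi=vg_j .
\]
Then $v$ is tame, and $\varphi$ is summable and regular with uniform constants. Write
$\xi=\nabla\log\tilde u$ and $\zeta=\nabla\log Z$. We have $\nabla v=v(\theta\xi+s\zeta)$ and
$v\nabla g_j=\nabla\varphi-\varphi(\theta\xi+s\zeta)$. It follows that
\begin{equation}\label{eq:id}
\fa(v,g_j)=\theta\,\fa(\tilde u,\varphi/\tilde u)+s\,\fa(Z,\varphi/Z)
+\iint\varphi\big(\theta[\xi]+s[\zeta]-[\theta\xi+s\zeta]\big)\,dX .
\end{equation}
The form $[\cdot]$ is convex, so
$[\theta\xi+s\zeta]\le\frac{\theta^2}{1-s}[\xi]+s[\zeta]$. Since $1-s-\theta=s$, the last
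integral in \eqref{eq:id} is at least $\theta s\iint\varphi[\xi]\,dX$. By \eqref{eq:sum},
\[
\fa(Z,\varphi/Z)=\iint\frac{U\varphi}{Z}\,dm\ge\frac1{2M}\iint U\varphi\,dm .
\]
Inserting these two bounds and \eqref{eq:glue} into \eqref{eq:id}, we get
\[
\fa(v,g_j)\ge\Big(\frac s{2M}-\frac{C_1\theta}{s}\Big)\iint U\varphi\,dm .
\]
The right side is nonnegative when $(p-1)^2/p\ge8C_1M$. This is true for
$p=1+C(\sqrt M+M)$ with $C$ large.

Lemma \ref{lem:g}(a) now gives $\int v\,d\nu_j\le v_{B_0}$. Since $v\simeq M^su^\theta$,
\eqref{eq:lim} yields
\[
\int f^\theta\,d\w_{L_0}^X\lesssim u(X)^\theta=\Big(\int f\,d\w_L^X\Big)^\theta .
\]
Replace $f$ by $f^p$, and pass to Borel functions by approximation in
$L^p(\w_{L_0}^X+\w_L^X)$ and monotone convergence. \qed

\subsection{Proof of Theorem \ref{thm:Ainfty}}
We first show that $P$ is bounded. Cover $\Delta(\widehat X,K\delta(X))$ by surface balls of
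radius $\delta(X)/5$. In either case, the hypothesis on $\w_{L_0}$ gives
\begin{equation}\label{eq:wA}
\w_{L_0}^X(F)\le C_K\big(\mu(F)/\mu(\Delta_X)\big)^\gamma,\qquad
F\subset\Delta(\widehat X,K\delta(X)),\quad K\ge1 .
\end{equation}
Let $P^B=r_B^{-2}\iint_BG_{L_0}(\cdot,Y)\,dm(Y)$. By (B1), (B3) and Harnack's inequality,
$P^B(X)\lesssim\w_{L_0}^X(\Delta_B)$ for $X\in B$. Since $P^B\in W_0$ is a solution outside
$\overline B$, the maximum principle extends this bound to all $X\in\Omega$. In particular
$S_k=\sup P_k$ is finite.

Fix $X$ and a large $K$. Split $P_k=P'+P''$, where $P'$ collects the terms $\eps_B^2P^B$ with
$X_B\in B(\widehat X,K\delta(X))$. The function $P''$ is a solution in
$B(\widehat X,K\delta(X)/2)\cap\Omega$ and vanishes on the boundary. By (B2) we can fix $K$
so that $P''(X)\le S_k/2$. For $P'$ we have
\[
P'(X)\lesssim\int\mathcal A\,d\w_{L_0}^X,\qquad
\mathcal A:=\sum_{X_B\in B(\widehat X,K\delta(X))}\eps_B^2\mathbf 1_{\Delta_B}.
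\]
The function $\mathcal A$ is supported in $\Delta=\Delta(\widehat X,12K\delta(X))$. For
$\phi\ge0$, Carleson's embedding theorem gives
\[
\int\mathcal A\phi\,d\mu=\sum\eps_B^2\mu(\Delta_B)\fint_{\Delta_B}\phi\,d\mu
\lesssim\int_\Delta M_\mu\phi\,d\mu,
\]
where $M_\mu$ is the Hardy--Littlewood maximal operator. By duality,
$\fint_\Delta\mathcal A^q\,d\mu\le C_q$ for every $q<\infty$. Take $q>1/\gamma$ and apply
\eqref{eq:wA} to the level sets of $\mathcal A$. This gives $P'(X)\le C$. Thus
$S_k\le C+S_k/2$, and $P\le2C$.

Theorem \ref{thm:main}(ii) now gives
\begin{equation}\label{eq:pow}
\w_{L_0}^X(F)\le C\,\w_L^X(F)^{1/p}\qquad\text{for all $X$ and all Borel $F$.}
\end{equation}
Part (a) follows from \eqref{eq:pow} and Lemma \ref{lem:crit}(a). For (b), let
$F\subset\Delta_X$ satisfy $\sigma(F)\ge(1-\eta)\sigma(\Delta_X)$. If $\eta$ is small, then
$\w_{L_0}^X(F)\ge c/2$ by (B1) and \eqref{eq:wA}. So $\w_L^X(F)\ge c'$ by \eqref{eq:pow}, and
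Lemma \ref{lem:crit}(b) applies. \qed

\section{Proof of Theorem \ref{thm:DKP}}\label{sec:DKP}

\subsection{Reduction to a DKP operator}
We use the following theorem of \cite{HMMTZ}, which builds on \cite{KP}. Let $\Omega$ be as
in Theorem \ref{thm:DKP}. Let $A_0$ be uniformly elliptic and locally Lipschitz, with
$\delta|\nabla A_0|$ bounded and
\[
\iint_{B(x,r)\cap\Omega}|\nabla A_0|^2\delta\,dX\le Cr^n,\qquad x\in\pom,\ r>0 .
\]
Then $\w_{L_0}\in A_\infty(\sigma)$ if and only if $\pom$ is uniformly rectifiable.

We may take the matrix $\bar A_B$ of $\bar L_B$ to be symmetric with trace $n+1$, because
this does not change the solutions. Suppose that $\frac14B\cap\frac14B'\ne\emptyset$. By
\eqref{eq:tri} with $L$ as the middle operator,
\[
d(\bar L_B,\bar L_{B'};4B,\tfrac12B)\lesssim\mathcal E_B+\mathcal E_{B'} .
\]
Put $D=\bar A_{B'}-\bar A_B$ and $H=D-\frac{\tr(\bar A_BD)}{n+1}I$. Then
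\[
|H|\lesssim|D|,\qquad\tr(\bar A_BH)=0,\qquad\tr(\bar A_{B'}H)=\tr(D^2).
\]
So $q(X)=H(X-X_B)\cdot(X-X_B)$ is a solution of $\bar L_B$. Let $h$ be its approximant for
$\bar L_{B'}$. Integrate $q-h$ against $\bar L_{B'}\zeta$, where $\zeta$ is a bump function
on $\frac12B$. This gives $\tr(D^2)\lesssim(\mathcal E_B+\mathcal E_{B'})|H|$. Hence
\[
|\bar A_B-\bar A_{B'}|\lesssim\mathcal E_B+\mathcal E_{B'} .
\]

Define $A_0=\sum_B\eta_B\bar A_B$ and $\mathcal E_B^*=\sum_{B'\sim B}\mathcal E_{B'}$.
Chaining the last inequality along segments in $8B$, we find
\[
|A_0-\bar A_B|+r_B|\nabla A_0|\lesssim\mathcal E_B^*\qquad\text{on }8B .
\]
Therefore $A_0$ satisfies the hypotheses of \cite{HMMTZ}. By \eqref{eq:tri} with $\bar L_B$
as the middle operator, and Lemma \ref{lem:coef}(a),
\[
d(L,L_0;8B,B)+d(L_0,L;8B,B)\lesssim\mathcal E_B^* .
\]
The triple $(\Omega,dX,\sigma)$ satisfies (S2). So Theorem \ref{thm:Ainfty}(a), used in both
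directions, shows that $\w_L\in A_\infty(\sigma)$ if and only if
$\w_{L_0}\in A_\infty(\sigma)$. This proves the first assertion.

\subsection{Cases (1) and (2)}
Case (1) is Lemma \ref{lem:coef}(b) with $\bar A_B=\fint_{20B}A$. Case (2) is the next
lemma, which is stated after rescaling so that $B=B(0,1)$. Repeated indices are summed.

\begin{lemma}\label{lem:corr}
Suppose that there are solutions $\psi_k=X_k+\phi_k\in H^1(40B)$ of $L$, for
$1\le k\le n+1$, and a constant matrix $\bar A$ with $|\bar A|\lesssim1$, such that
\[
\|\phi_k\|_{L^2(40B)}+\|\Theta_k\|_{H^{-1}(40B)}\le\epsilon,\qquad
\Theta_k:=A\nabla\psi_k-\bar Ae_k .
\]
Suppose the same for $L^\top$, with $\psi_k^*,\phi_k^*,\Theta_k^*,\bar A^*$. Then $\bar L_B$
can be chosen so that $\mathcal E_B\lesssim\epsilon$.
\end{lemma}

\begin{proof}
We may assume that $\epsilon$ is small, since otherwise $\bar L_B=-\Delta$ will do. By
Caccioppoli's inequality, the gradients of $\psi_k$ and $\psi_k^*$ are bounded in
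$L^2(30B)$.

Let $0\le\zeta\in C_c^\infty(B)$ have integral $1$, and let $\xi,\xi'$ be unit vectors. Put
$\psi=\xi_k\psi_k$, and let $\psi'$ be $\xi_k'\psi_k$ or $\xi_k'\psi_k^*$. Then
\[
\int\zeta A\nabla\psi\cdot\nabla\psi'=-\int\psi'A\nabla\psi\cdot\nabla\zeta
=-\int(\xi'\cdot X)\,\bar A\xi\cdot\nabla\zeta+O(\epsilon)=\bar A\xi\cdot\xi'+O(\epsilon).
\]
Exchanging the roles of $L$ and $L^\top$ gives $|\bar A^*-\bar A^\top|\lesssim\epsilon$.
Now take $\psi'=\psi$. Since $\int\zeta\nabla\psi=\xi+O(\epsilon)$, Jensen's inequality
shows that $\bar A\xi\cdot\xi\ge1/(2\Lambda)$. We let $\bar L_B$ have the matrix $\bar A$,
and fix a ball $B'$ as in the definition of $\mathcal E_B$.

Let $\bar L_Bh=0$ in $2B'$, with oscillation $1$. Put $z=h+\phi_k\partial_kh$. Since
$\div\Theta_k=0$,
\[
\div(A\nabla z)=\Theta_k\cdot\nabla\partial_kh+\div(\phi_kA\nabla\partial_kh).
\]
This is $O(\epsilon)$ in $H^{-1}(B')$. So the solution of $L$ in $B'$ with the boundary
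values of $z$ is within $O(\epsilon)$ of $h$ in $L^2(B')$.

Conversely, let $Lu=0$ in $2B'$, with oscillation $1$. By Meyers' estimate,
$\|\nabla u\|_{L^q(B')}\lesssim1$ for some $q>2$. Let $\chi\in C_c^\infty(40B)$ equal $1$ on
$30B$, and define antisymmetric matrices
\[
\Sigma_k^{ij}=\partial_j\Delta^{-1}(\chi\Theta^*_{k,i})-\partial_i\Delta^{-1}(\chi\Theta^*_{k,j}).
\]
Then $\partial_j\Sigma_k^{ij}=\chi\Theta_{k,i}^*-\partial_i\Delta^{-1}(\Theta_k^*\cdot\nabla\chi)$.
On $20B$ we therefore have
\[
A^\top\nabla\psi_k^*=\bar A^\top e_k+\div\Sigma_k+\rho_k,\qquad
\|\Sigma_k\|_{L^2}+\|\rho_k\|_{L^2}\lesssim\epsilon .
\]
Test $Lu=0$ with $\zeta+\phi_k^*\partial_k\zeta$, where $\zeta\in C_c^\infty(B')$. Using the
antisymmetry of $\Sigma_k$, we obtain
\[
\int\bar A\nabla u\cdot\nabla\zeta=\int\Sigma_k^{ij}\partial_iu\,\partial_j\partial_k\zeta
-\int\phi_k^*A\nabla u\cdot\nabla\partial_k\zeta-\int(\rho_k\cdot\nabla u)\,\partial_k\zeta .
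\]
So $\bar L_Bu=\div\div F+\div F'$ in $B'$, where $F$ and $F'$ are $O(\epsilon)$ in $L^s(B')$
for some $s>1$. Extend $F$ and $F'$ by zero, and convolve the right side with the
fundamental solution of $\bar L_B$. By the Calder\'on--Zygmund theorem the result is
$O(\epsilon)$ in $L^s(B')$. Subtracting it from $u$ leaves a solution of $\bar L_B$.
\end{proof}

\subsection{Case (3)}
Regard $A(x)$ as defined on $\ree$, and let $S$ be its symmetric part. For a cube
$R\subset\ree$ put $\langle F,G\rangle_R=\fint_RSF\cdot G$. Let $\Pi_R$ be the orthogonal
projection, for this inner product, onto the gradients of $H^1(R)$ solutions of $L$. Define
\[
F_k=S^{-1}e_k,\qquad F_{n+1+k}=S^{-1}A^\top e_k,\qquad1\le k\le n+1 .
\]
The numbers $\langle G,F_i\rangle_R$ are the components of $\fint_RG$ and $\fint_RAG$.

Let $\Gamma_R$ be the Gram matrix of the fields $\Pi_RF_i$. It is bounded and nonnegative.
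Its upper left block $\Gamma_R'$, of size $n+1$, satisfies $\Gamma'_R\ge cI$. Indeed, the
solution with boundary values $\xi\cdot X$ has mean gradient $\xi$ and gradient of norm
$\lesssim|\xi|$, so that $|\xi|^2\lesssim|\xi|(\Gamma_R'\xi\cdot\xi)^{1/2}$.

Let $R'$ run over the dyadic subcubes of $R$ at depth $j$. Solutions in $R$ restrict to
solutions in each $R'$. Hence $\avg_{R'}\Gamma_{R'}-\Gamma_R$ is the Gram matrix of the
fields equal to $\Pi_{R'}F_i-\Pi_RF_i$ on each $R'$. In particular it is nonnegative, and
its product with $\Gamma_R$ has nonnegative trace. With
$\Phi(R)=\tr\Gamma_R+\tr(\Gamma_R^2)$, this gives
\begin{equation}\label{eq:gam}
\gamma_j(R)^2:=\avg_{R'}\Phi(R')-\Phi(R)\ge
\avg_{R'}\Big(|\Gamma_{R'}-\Gamma_R|^2+\sum_i\|\Pi_{R'}F_i-\Pi_RF_i\|_{R'}^2\Big).
\end{equation}

Rescale $R$ to unit size. Let $\psi_k$ be the solution with gradient
$\sum_{l\le n+1}(\Gamma_R')^{-1}_{kl}\Pi_RF_l$ and with the same mean as $X_k$. Then
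$\fint_R\nabla\psi_k=e_k$. Define $\bar Ae_k=\fint_RA\nabla\psi_k$, and let
\[
T=(\nabla\psi_k-e_k,\ A\nabla\psi_k-\bar Ae_k).
\]
The averages of $T$ over $R'$ are bounded linear combinations of the numbers
\[
\langle\Pi_RF_l,F_i\rangle_{R'}-\langle\Pi_RF_l,F_i\rangle_R
=\langle\Pi_RF_l-\Pi_{R'}F_l,F_i\rangle_{R'}+(\Gamma_{R'}-\Gamma_R)_{li}.
\]
Let $\E_j$ denote averaging over the cubes of depth $j$. By \eqref{eq:gam},
$\|\E_jT\|_{L^2(R)}\lesssim\gamma_j(R)$. For $\zeta\in H^1(R)$ we have
$\|\E_j\zeta-\E_{j-1}\zeta\|_2\lesssim2^{-j}\|\nabla\zeta\|_2$. Since $\E_0T=0$, it follows
that
\[
\|T\|_{H^{-1}(R)}\lesssim\epsilon(R):=\sum_{j\ge1}2^{-j}\gamma_j(R).
\]
By the Ne\v cas inequality, $\|\psi_k-X_k\|_{L^2(R)}\lesssim\epsilon(R)$ as well.

So far we have not used the independence of $t$. It implies that for $R=Q\times J$ the
quantities $\Phi$, $\gamma_j$ and $\epsilon$ depend only on $Q\subset\R^n$. Since $\Phi$ is
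bounded, telescoping in any dyadic grid of $\R^n$ gives
\[
\sum_{Q\subset Q_0}\gamma_j(Q)^2|Q|\lesssim j|Q_0|,\qquad\text{and hence}\qquad
\sum_{Q\subset Q_0}\epsilon(Q)^2|Q|\lesssim|Q_0| .
\]
The same construction applies to $L^\top$.

Each ball $40B$ lies in a cube $Q\times J$ of side $\simeq r_B$, with $Q$ taken from one of
finitely many shifted dyadic grids. Each $Q$ is used for boundedly many $B$. So Lemma
\ref{lem:corr} applies with square Carleson errors. \qed

\section{Proof of Theorem \ref{thm:iff}}\label{sec:iff}

\subsection{Proof of (a) $\Longrightarrow$ (b) $\Longrightarrow$ (c)}
By Lemma \ref{lem:coef}(b), $d(L,-\Delta;8B,B)\lesssim\fint_{2B}b$. The ball $2B$ meets
boundedly many boxes $I_Q$, all of side $\simeq r_B$, and each box meets boundedly many such
balls. So this sequence is square Carleson, and Theorem \ref{thm:Ainfty}(a) gives (b).
Statement (c) is a special case of (b).

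\subsection{Proof of (c) $\Longrightarrow$ (a)}
Let $I_Q^*$ be the concentric dilate $\frac32I_Q$, and let $Y_Q$ be its centre. Divide the
dyadic cubes into finitely many classes, within each of which the boxes $I_Q^*$ are
disjoint. It suffices to prove (a) with the sum restricted to one class $\mathcal Q$. For
$\xi\in\{-1,1\}^{\mathcal Q}$ and a small $\tau>0$, put
\[
a_\xi=1+\tau\sum_{Q\in\mathcal Q}\xi_Q\,b\,\mathbf 1_{I_Q}.
\]
Let $\w_\xi$ and $G_\xi$ be the elliptic measure and Green function of $-\div(a_\xi\nabla)$.
Let $f_Q$ be the translates and dilates of a fixed smooth bump function, with
$0\le f_Q\le1$ and $f_Q$ supported in $\frac12Q$.

\begin{lemma}\label{lem:flip}
There are $\tau,R,c>0$, depending only on $n$, with the following property. Let
$Q\in\mathcal Q$ satisfy $Q\subset Q_0$ and $\ell(Q)\le\ell(Q_0)/R$, and let $X=Y_{Q_0}$.
Suppose that $\xi$ and $\xi'$ differ only at $Q$, with $\xi_Q=1$. Then
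\[
\int f_Q\,d\w_\xi^X-\int f_Q\,d\w_{\xi'}^X\ge c\,\beta_Q\big(\w_\xi^X(Q)+\w_{\xi'}^X(Q)\big).
\]
\end{lemma}

\begin{proof}
Rescale so that $\ell(Q)=1$, and omit the index $Q$ from $I$, $I^*$ and $\beta$.

Let $v$ be a solution in $I^*$ for one of the coefficients $1\pm\tau b\mathbf 1_I$. Let $v_0$
be harmonic in $I^*$, with $|\nabla v_0|\lesssim1$ and $\|v-v_0\|_{L^2(I^*)}\le\eta$. We
claim that for small $\tau$,
\begin{equation}\label{eq:D}
D:=\|b^{1/2}\nabla(v-v_0)\|_{L^2(I)}\lesssim(\eta+\tau)\beta^{1/2}.
\end{equation}
Let $z\in H_0^1(I^*)$ solve $\Delta z=\Delta v=\mp\tau\div(b\mathbf 1_I\nabla v)$. Then
$\|z\|_{H^1}\lesssim\tau(D+\beta^{1/2})$. The function $v-z-v_0$ is harmonic in $I^*$, so its
gradient is $\lesssim\eta+\tau(D+\beta^{1/2})$ on $I$. Therefore
$D\lesssim\eta\beta^{1/2}+\tau(D+\beta^{1/2})$, which gives \eqref{eq:D}.

Let $u$ be the solution for $a_\xi$ with datum $f_Q$, and let $u_0$ be the Poisson integral
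of $f_Q$. The energy estimate gives $\|u-u_0\|_{L^2(I^*)}\lesssim\tau$. The Poisson kernel
has negative $t$-derivative where $|x-y|^2<nt^2$. For $(x,t)\in I$ and $y\in\frac12Q$ we
have $|x-y|\le\frac34\sqrt n$ and $t\ge1$. Hence $\partial_tu_0\le-c$ on $I$.

Let $v=G_{\xi'}(X,\cdot)/G_{\xi'}(X,Y_Q)$. This is a positive solution in a half-ball of
radius $R$ about the centre of $Q$, and it vanishes on the flat boundary. Let $\tau\to0$ and
$R\to\infty$ along any sequence of such configurations. By the Harnack, Carleson and
boundary H\"older estimates \cite{K}, a subsequence of the functions $v$ converges locally
uniformly on $\overline{\ree_+}$. The limit is a positive harmonic function that vanishes on
$\R^n$ and equals $1$ at $Y_Q$, so it is $v_0=2t/3$. Thus, given $\eta>0$, we have
$\|v-v_0\|_{L^2(I^*)}\le\eta$ once $\tau$ is small and $R$ is large.

Apply \eqref{eq:D} to the pairs $(u,u_0)$ and $(v,v_0)$. For $\eta$ and $\tau$ small,
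\[
-\iint_Ib\,\nabla u\cdot\nabla v\ge-\frac23\iint_Ib\,\partial_tu_0-C(\eta+\tau)\beta\ge c\beta .
\]
We now fix $\tau$ and $R$. We have $a_\xi-a_{\xi'}=2\tau b\mathbf 1_I$, and
$G_{\xi'}(X,Y_Q)\simeq\w_{\xi'}^X(Q)$ by \cite{K}. So Green's formula gives
\[
\int f_Q\,d\w_\xi^X-\int f_Q\,d\w_{\xi'}^X
=-2\tau\iint_Ib\,\nabla u\cdot\nabla G_{\xi'}(X,\cdot)\ge c\beta\,\w_{\xi'}^X(Q).
\]
The same difference equals $-2\tau\iint_Ib\,\nabla u'\cdot\nabla G_\xi(X,\cdot)$, where $u'$
is the solution for $a_{\xi'}$ with datum $f_Q$. The same argument bounds this below by
$c\beta\,\w_\xi^X(Q)$.
\end{proof}

Assume (c). We first extract a uniform bound. Define
\[
N(\xi)=\sup_{Q_0}\ \sup_{f\in C_c(\operatorname{int}Q_0)}
\Big(\int f\,d\w_\xi^{Y_{Q_0}}-\fint_{Q_0}(e^f-1)\,dx\Big).
\]
Since $\w_\xi\in A_\infty$, the densities $k=|Q_0|\,d\w_\xi^{Y_{Q_0}}/dx$ satisfy
$\sup_{Q_0}\fint_{Q_0}k^q<\infty$ for some $q>1$. The inequality $fk-e^f\le k\log k-k$ then
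shows that $N(\xi)<\infty$.

If $\xi^j\to\xi$ in the product topology, then $a_{\xi^j}\to a_\xi$ pointwise. By the energy
estimate, $\w_{\xi^j}^X\to\w_\xi^X$ weakly. Hence $N$ is lower semicontinuous. By Baire's
theorem, $N\le N_0$ on a set obtained by fixing finitely many signs. Let
$\mathcal Q'\subset\mathcal Q$ be the family of remaining cubes. Choose their signs
independently and uniformly at random, and write $\E$ for the expectation.

Fix $Q_0$ and put $X=Y_{Q_0}$. Let $\mathcal G$ be a finite family of cubes
$Q\in\mathcal Q'$ with $Q\subset Q_0$ and $\ell(Q)\le\ell(Q_0)/R$. With $c$ from Lemma
\ref{lem:flip}, put
\[
T_\xi=\sum_{Q\in\mathcal G}\Big(c\beta_Q\xi_Qf_Q-\frac12c^2\beta_Q^2f_Q^2\Big).
\]
Since $\cosh s\le e^{s^2/2}$, we have $\E e^{T_\xi(x)}\le1$ for every $x$. The definition of
$N$ therefore gives $\E\int T_\xi\,d\w_\xi^X\le N_0$. On the other hand, Lemma
\ref{lem:flip} gives
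\[
\E\Big(\xi_Q\int f_Q\,d\w_\xi^X\Big)\ge c\beta_Q\,\E\,\w_\xi^X(Q).
\]
Since $f_Q^2\le\mathbf 1_Q$, we conclude that
\[
\frac{c^2}2\,\E\sum_{Q\in\mathcal G}\beta_Q^2\,\w_\xi^X(Q)\le N_0 .
\]

Let $\mathcal G$ increase to the family of all admissible cubes. The cubes left out belong
to boundedly many generations or to the finite set $\mathcal Q\setminus\mathcal Q'$. So for
some $\xi$ with $N(\xi)\le N_0$,
\[
\int\mathcal A_{Q_0}\,d\w_\xi^X\le C,\qquad
\mathcal A_{Q_0}:=\sum_{Q\in\mathcal Q,\ Q\subset Q_0}\beta_Q^2\mathbf 1_Q,
\]
with $C$ independent of $Q_0$. We have $\w_\xi^X(Q_0)\ge c_0>0$. By Chebyshev's inequality,
the set $F=\{x\in Q_0:\mathcal A_{Q_0}(x)\le2C/c_0\}$ satisfies $\w_\xi^X(F)\ge c_0/2$.

The inequality that defines $N(\xi)$ extends to bounded Borel functions on $Q_0$, because
$\w_\xi^X\ll dx$. With $f=s\mathbf 1_F$ it gives $sc_0/2\le N_0+e^s|F|/|Q_0|$. Choosing
$s=2(N_0+1)/c_0$, we obtain $|F|\ge e^{-s}|Q_0|$.

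Thus, for every $Q_0$, the function $\mathcal A_{Q_0}$ is bounded by a fixed constant on a
fixed proportion of $Q_0$. By the John--Nirenberg lemma for Carleson sequences
\cite[Chapter IV.1]{DS}, this implies $\sup_{Q_0}\fint_{Q_0}\mathcal A_{Q_0}\,dx<\infty$.
This is (a) for the class $\mathcal Q$. \qed

\end{document}
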